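# Real eigenvalues of isotropic random matrices and annihilating Brownian motions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a random real matrix whose law is invariant under left and right orthogonal multiplication. We prove that, in every dimension, its real eigenvalues are distributed as the survivors of a system of annihilating Brownian bridges, while the annihilated pairs give the moduli of its complex eigenvalues. We obtain exact finite-dimensional forms of two known coincidences, which link annihilating Brownian motions to the real Ginibre ensemble and to the zeros of Gaussian power series. We prove that annihilating Brownian motions give the universal law of real eigenvalues, in the bulk and at the edge, for real single ring ensembles. We also prove the real Dedieu–Shub inequality between mean eigenvalue moduli and Lyapunov exponents, with the sharp constant one. This answers a question of Burns, Pugh, Shub and Wilkinson.

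## 1. Introduction

This paper explains why annihilating Brownian motions (ABM) describe the real eigenvalues of random matrices. Two instances of this phenomenon underlie the work of FitzGerald, Tribe and Zaboronski [12]. First, the real eigenvalues of a large real Ginibre matrix have the same limiting law as ABM at a fixed time, in the bulk [31] and at the edge [17]. Second, the times at which ABM leave a half-line have, after a change of variable, the law of the real zeros of the Gaussian power series [12]. Both facts were found by computing two limiting Pfaffian kernels and comparing them, and the second is described in [12] as a coincidence.

**Background.** The obvious explanation fails: when the matrix entries perform Brownian motions, the real eigenvalues do not perform ABM [32]. We start instead from a theorem of Kostlan [22]. The moduli of the eigenvalues of a *complex* Ginibre matrix are distributed as a set of independent variables, namely the lengths produced by the Gram–Schmidt procedure. The same comparison holds for all unitarily bi-invariant complex matrices, see [8, 21]. It cannot hold for real matrices, since conjugate eigenvalues have equal moduli.

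**The correspondence.** Theorem 1 shows that annihilation is exactly the correction needed over the reals. Let $r_1,\dots,r_n$ be the Gram–Schmidt lengths of an orthogonally bi-invariant matrix. Give each index $k$ a random sign, and run a Brownian bridge from $k$ to $\log r_k$. Let bridges of equal sign annihilate when they meet. Then, in law, a surviving index $k$ gives a real eigenvalue $\pm r_k$, and an annihilated pair $\{k,l\}$ gives a conjugate pair of modulus $\sqrt{r_kr_l}$. The singular values may have any law, and in particular may be deterministic.

**Approach to the proofs.** The law of the Gram–Schmidt lengths is an exponential tilt of a symmetric measure. Equally spaced starting points cancel the tilt, so two bridges can be exchanged when they meet. This expresses the generating functional of the particle system as the expectation of a Pfaffian. The real Schur decomposition and a calculation for $2\times2$ matrices give the same expectation for the eigenvalues.

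**Application examples.** ABM started from the eigenvalues of a Gaussian symmetric matrix form, at time $1/2$, exactly the real spectrum of a real Ginibre matrix of the same size. ABM started from the singular values of a Gaussian matrix have exit times that give exactly the real spectrum of a truncated orthogonal matrix (Theorem 2).

For $O_1D_nO_2$, with $O_1,O_2$ Haar orthogonal and $D_n$ deterministic, the real eigenvalues converge locally to ABM (Theorem 3). Their density is proportional to the square root of the density of complex eigenvalues, as predicted by Tarnowski [30].

Finally, for every invertible real matrix $A$,
$$
\int_{SO(n)}\log(\text{spectral radius of }OA)\,dO\ \ge\ \int_{S^{n-1}}\log|Av|\,dv, \tag{1}
$$
and a similar inequality holds for the $j$ largest eigenvalues (Theorem 6). Inequality (1) was asked for by Burns, Pugh, Shub and Wilkinson [7], in connection with the search for positive Lyapunov exponents in families of dynamical systems.

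**Literature review.** The real eigenvalues of the Ginibre ensemble were analysed in [10, 9, 27, 16, 6]. Pfaffian methods extend to truncated orthogonal matrices and to certain products, see [15, 11]. For matrices with independent entries, bulk universality is proved in [26]. For general bi-invariant matrices the global and local laws of the complex spectrum are known [19, 5], but we know of no earlier limit theorem for their real eigenvalues.

Dedieu and Shub [8] proved the unitary version of Theorem 6 and asked for the real one. The case $n=2$ follows from [8] and from Avila and Bochi [4]. For general $n$, Armentano, Chinta, Sahi and Shub [2] proved a version that loses a factor $\binom nj$.

Several of our tools are classical. Lemma 4 is the Weyl group symmetry of the Harish-Chandra transform, and Lemma 10 is a form of the elliptic term in Selberg's trace formula. Path exchange goes back to Karlin and McGregor [20], and its Pfaffian form to Stembridge [29]. Letting annihilated pairs run on as ghosts is a device used by Śniady [28], and Lemma 9 is close to his formulae. The thinning relation between coalescence and annihilation is due to Arratia [3].

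**Paper organisation.** Section 2 states the three main theorems and Section 3 gives applications. Theorems 1, 2 and 3 are proved in Sections 4, 5 and 6.

## 2. Statement of results

### 2.1. Background

**2.1.1. Isotropic matrices.** A random real $n\times n$ matrix $M$ is *isotropic* if it is almost surely invertible and its law is unchanged by multiplication on either side by an orthogonal matrix. Equivalently, $M$ has the law of $O_1DO_2$, where the factors are independent, $O_1,O_2$ are Haar distributed on $O(n)$, and $D$ is positive and diagonal.

Let $r_k$ be the distance from the $k$th column of $M$ to the span of columns $k+1,\dots,n$, and let $h_k=\log r_k$. Thus $M=QL$, with $Q$ orthogonal and $L$ lower triangular with diagonal $(r_k)$.

We write $\Lambda(M)$ for the set of real eigenvalues. We write $\Pi(M)$ for the multiset of moduli of non-real eigenvalues, with one entry for each conjugate pair. Put $\Delta(y)=\prod_{k<l}(y_l-y_k)$.

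**2.1.2. Annihilating paths.** Take finitely many continuous paths with distinct starting points, such that two different pairs of paths never meet at the same instant. Each path starts out *single*. When two single paths meet they become a *pair*. Paired paths run on, but take no part in later pairings. For independent Brownian paths, the single ones form ABM.

For $J=\mathbb R$ or $J=(-\infty,0]$, start coalescing Brownian motions from a countable dense subset of $J$. Their positions at a positive time form a point process of locally finite intensity, whose law does not depend on the subset. Take this process at time $1/2$, keep each point independently with probability $1/2$, and call the result $\Xi_J$. This is ABM at time $1/2$ under the maximal entrance law on $J$. The processes $\Xi_{\mathbb R}$ and $\Xi_{(-\infty,0]}$ are also the bulk and edge limits of the real Ginibre ensemble [31, 17, 12].

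### 2.2. The spectrum of an isotropic matrix

Fix any $t>0$. Let $\epsilon_1,\dots,\epsilon_n$ be independent uniform signs, independent of $M$, and put $y_k=\epsilon_kr_k$. Given $M$ and the signs, let $W_1,\dots,W_n$ be independent Brownian bridges on $[0,t]$ with
$$
W_k(0)=kt,\qquad W_k(t)=h_k .
$$
Apply the pairing rule to the paths $\epsilon_ke^{W_k}$ on $[0,t)$. The rule is well defined, because on $[0,s]$ with $s<t$ the law of $W$ is absolutely continuous with respect to Wiener measure.

**Theorem 1.** *For every isotropic matrix $M$,*
$$
\big(\Lambda(M),\,\Pi(M)\big)\ \overset{d}{=}\ \Big(\{y_k: k\text{ remains single}\},\ \{\sqrt{r_kr_l}:\{k,l\}\text{ is a pair}\}\Big).
$$

**Remark 1.** This is an identity in law, and it does not describe the arguments of the complex eigenvalues. The sign of $\det M$ is the product of the signs of the real eigenvalues, so it corresponds to $\prod_k\epsilon_k$.

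**Remark 2.** If the $h_k$ are independent $N(kt+c,t)$ variables, then the $W_k$ are independent Brownian motions with a common drift. This is the case for Brownian motion on $GL_n(\mathbb R)$ started from a Haar orthogonal matrix [25]. The logarithms of its positive eigenvalues are therefore exactly ABM started from a thinned arithmetic progression.

### 2.3. Exact identities for two classical ensembles

**Theorem 2.** *Let $n\ge1$.*

*(i) Let $G$ be an $n\times n$ matrix of independent $N(0,1)$ entries. Start ABM from the eigenvalues of $(G+G^T)/\sqrt8$. The particles alive at time $1/2$ have the law of $\Lambda(G)$.*

*(ii) Let $\ell\ge1$ be an integer. Start particles from the singular values of an $n\times(n+\ell-1)$ matrix of independent $N(0,1)$ entries. Let them move independently by $dX=dB-\frac{\ell-1}{2X}\,dt$, annihilate on meeting, and exit on reaching $0$. If $\tau_1,\tau_2,\dots$ are the exit times, then $\{(\tau_i-1)/(\tau_i+1)\}$ has the law of $\Lambda(T)$, where $T$ is the $n\times n$ corner of a Haar matrix in $O(n+\ell)$.*

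**Remark.** When $\ell=1$ the particles in (ii) are Brownian, and $\Lambda(T)$ converges as $n\to\infty$ to the real zeros of the Gaussian power series [13]. In both parts the starting points become dense as $n$ grows. Thus Theorem 2 is the finite form of the two coincidences in the introduction.

### 2.4. Universality in the bulk and at the edge

Let $M_n=O_1D_nO_2$, where the $D_n$ are deterministic, with diagonal entries in a fixed compact subset of $(0,\infty)$. Suppose that the empirical law of these entries converges to a measure $\mu$ which is not a point mass. Put
$$
x_-=\Big(\int s^{-2}d\mu\Big)^{-1/2},\qquad x_+=\Big(\int s^2d\mu\Big)^{1/2},\qquad \mathcal S(w)=\int\frac{d\mu(s)}{w+s^2}.
$$
Define $F$ by the parametrisation
$$
x^2=\frac1{\mathcal S(w)}-w,\qquad F(x)=w\,\mathcal S(w),\qquad w>0. \tag{2}
$$
Both right-hand sides have positive derivative in $w$, the first by the Cauchy–Schwarz inequality. So $F$ is a smooth increasing bijection from $(x_-,x_+)$ to $(0,1)$.

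Let $\varrho(x)=F'(x)/(2\pi x)$. This is the limiting density of complex eigenvalues at modulus $x$ in the single ring theorem [19], although we shall not use that fact. The proof below shows that $\varrho$ has the boundary value
$$
\varrho(x_+)=\frac{x_+^2}{\pi\left(\int s^4d\mu-x_+^4\right)}.
$$

**Theorem 3.** *The following hold as $n\to\infty$.*

*(i) For $x\in(x_-,x_+)$, the point process $\sqrt{\pi n\varrho(x)}\,(\Lambda(M_n)-x)$ converges in law to $\Xi_{\mathbb R}$.*

*(ii) Let $x_n=(n^{-1}\operatorname{Tr}D_n^2)^{1/2}$. Then $\sqrt{\pi n\varrho(x_+)}\,(\Lambda(M_n)-x_n)$ converges in law to $\Xi_{(-\infty,0]}$, and its largest point converges in law to the largest point of the limit.*

*(iii) For bounded continuous $\varphi$,*
$$
\frac1{\sqrt n}\,\mathbb E\sum_{\lambda\in\Lambda(M_n)}\varphi(\lambda)\ \longrightarrow\ \int_{x_-<|x|<x_+}\varphi(x)\sqrt{\varrho(|x|)/2}\;dx .
$$

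**Remark.** The negative axis and the inner edge are covered by applying the theorem to $-M_n$ and $M_n^{-1}$. The gap asymptotics of [12] therefore apply to the local limits of all these ensembles.

## 3. Applications

The next two lemmas are used throughout the paper.

**Lemma 4.** *If $M$ is isotropic, the measure $\mathcal A(dh)=e^{-\sum_kkh_k}\,\mathbb P[h\in dh]$ is invariant under permutations of the coordinates. Moreover $\mathbb E\,e^{h_k-h_{k+1}}=1$.*

**Proof.** Rotate columns $k,k+1$ of $M$ by an independent uniform angle. This preserves the law of $M$ and the values $r_j$ for $j\ne k,k+1$. Project the two original columns orthogonally to the later ones. In an orthonormal basis of their plane, the projections form an invertible $2\times2$ matrix $Z$. After the rotation,
$$
r_{k+1}=|Zv|,\qquad r_k=|\det Z|/|Zv|,
$$
with $v$ uniform on the unit circle.

The circle map $v\mapsto v'=Zv/|Zv|$ has Jacobian $|\det Z|/|Zv|^2=r_k/r_{k+1}$. Also $r_k=|Z'v'|$, where $Z'=|\det Z|\,Z^{-1}$ has the same singular values as $Z$. So, if $\tilde h$ is $h$ with coordinates $k,k+1$ interchanged,
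$$
\mathbb E[\psi(\tilde h)\,e^{h_k-h_{k+1}}]=\mathbb E\,\psi(h)\qquad\text{for all }\psi\ge0 .
$$
This says that $\mathcal A$ is invariant under the interchange. Taking $\psi=1$ gives the last claim. ∎

An *exchange* swaps the continuations of two paths from a time at which they meet.

**Lemma 5.** *Let $W'$ be obtained from $W$ by a bounded number of successive exchanges at stopping times, the paths to be exchanged being chosen using only the signs and the past of $W$. Then $(\epsilon,W')$ has the law of $(\epsilon,W)$.*

**Proof.** Let $p_t$ be the heat kernel and let $s<t$. With respect to Wiener measure started from $(t,2t,\dots,nt)$, the law of $W$ on $[0,s]$ has density
$$
\int\prod_k\frac{p_{t-s}(W_k(s),h_k)}{p_t(kt,h_k)}\,\mathbb P[h\in dh]
=C\int e^{|h|^2/2t}\prod_kp_{t-s}(W_k(s),h_k)\,\mathcal A(dh).
$$
By Lemma 4 this is a symmetric function of $W(s)$. For fixed signs, the exchanges preserve Wiener measure by the strong Markov property, and they only permute the coordinates of $W(s)$. The two laws therefore agree on $[0,s]$. Continuity of the paths extends this to $[0,t]$. ∎

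### 3.1. The Dedieu–Shub inequality for real matrices

List eigenvalues so that $|\lambda_1|\ge\dots\ge|\lambda_n|$. For a subspace $V$, let $\operatorname{vol}(A|_V)$ be the factor by which $A$ multiplies volumes in $V$.

**Theorem 6.** *For every $A\in GL_n(\mathbb R)$ and $1\le j\le n$,*
$$
\int_{SO(n)}\sum_{i=1}^j\log|\lambda_i(OA)|\,dO\ \ge\ \int_{\mathrm{Gr}(j,n)}\log\operatorname{vol}(A|_V)\,dV, \tag{3}
$$
*where both measures are the invariant probability measures. The same holds with $O(n)$ in place of $SO(n)$.*

**Proof.** Let $M=O_1AO_2$. Put $\hat h_k=h_k$ if $k$ remains single, and $\hat h_k=(h_k+h_l)/2$ if $\{k,l\}$ is a pair.

Fix $k\ne l$, and exchange $W_k$ and $W_l$ at the time they are paired with each other, if that happens. This preserves the event that $\{k,l\}$ is a pair, and on that event it interchanges the endpoints $h_k,h_l$. By Lemma 5,
$$
\mathbb E\big[(h_l-h_k)\,\mathbb I(\{k,l\}\text{ is a pair})\,\big|\,\epsilon\big]=0 .
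$$
Summing over $l$ gives $\mathbb E[\hat h_k\mid\epsilon]=\mathbb E\,h_k$.

The matrix $M$ is conjugate to $O_2O_1A$. By Theorem 1 and Remark 1 following it, the left side of (3) is the expected sum of the $j$ largest $\hat h_k$, conditional on $\prod_k\epsilon_k=\operatorname{sgn}\det A$. This sum is at least $\hat h_{n-j+1}+\dots+\hat h_n$, whose conditional expectation is $\mathbb E\log(r_{n-j+1}\cdots r_n)$. The product $r_{n-j+1}\cdots r_n$ is the volume spanned by the last $j$ columns of $M$, so this expectation is the right side of (3). For $O(n)$, omit the conditioning. ∎

**Remark.** Integrate (3) against a left orthogonally invariant law for which $\log\|A^{\pm1}\|$ are integrable. The right side becomes the sum of the $j$ largest Lyapunov exponents of the i.i.d. product. This is the real analogue of the theorem of [8]. When $n=2$ and $\det A>0$, the two signs agree and $\hat h_2\ge\hat h_1$ always. Then (3) is an equality, in agreement with [4], so the constant one cannot be improved.

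### 3.2. Coalescing bridges and the density of real eigenvalues

Fix a ranking of the indices, and define a coalescing system from $W$ without using the signs. Each index starts as a cluster, of which it is the leader. When the paths of two leaders meet, their clusters merge under the leader of higher rank. The *trajectory* of an index follows the path of its current leader. Let $\mathcal C$ be the set of final positions of the clusters.

**Corollary 7.** *The law of the trajectories does not depend on the ranking. The logarithms of the positive eigenvalues of $M$ are distributed as $\mathcal C$ with each point kept independently with probability $1/2$. For measurable $\varphi\ge0$,*
$$
\mathbb E\sum_{\lambda\in\Lambda(M)}\varphi(\log|\lambda|)=\mathbb E\sum_{z\in\mathcal C}\varphi(z)
=\mathbb E\,\varphi(h_n)+\sum_{k<n}\mathbb E\big[\varphi(h_k)\,(1-e^{h_k-h_{k+1}})_+\big]. \tag{4}
$$

**Proof.** Run the system with one ranking. At each merger, make an exchange if necessary so that the merged trajectory is carried by the leader for a second ranking. The trajectories are then those of the exchanged paths $W'$ under the second ranking. Lemma 5 gives the first claim.

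Call a cluster odd if it contains an odd number of plus signs. We make exchanges so as to maintain two properties: each trajectory is carried by the $W'$-path of a member of its cluster, and the single plus paths of $W'$ are exactly the carriers of the odd clusters. Both hold initially. When an odd and an even cluster merge, we let the carrier of the odd one continue as carrier. When two odd clusters merge, their carriers become a pair. Mergers of two even clusters need no exchange.

By Lemma 5 and Theorem 1, the logarithms of the positive eigenvalues are distributed as the final positions of the odd clusters. Given $W$, the parities of the clusters are independent and uniform. This proves the second claim. The first equality in (4) follows because $-M$ has the law of $M$.

Clusters are intervals of indices, and we count each by its largest index. An index $k<n$ is the largest in its cluster exactly when trajectories $k$ and $k+1$ never meet. To compute its contribution, rank these two indices highest. The difference $W_{k+1}-W_k$ is a bridge of variance $2$ per unit time from $t$ to $h_{k+1}-h_k$. By the reflection principle it avoids zero with conditional probability $(1-e^{h_k-h_{k+1}})_+$. ∎

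### 3.3. Products of random matrices

Let $p(M)$ be the probability that all eigenvalues of $M$ are real. Lakshminarayan [23] observed numerically that for products of Gaussian matrices this probability increases to one with the number of factors. The limit was proved by Forrester [14]. The monotonicity holds for all isotropic factors.

**Corollary 8.** *If $M$ and $M'$ are independent and isotropic, then $p(M'M)\ge p(M)$.*

**Proof.** If no pair is formed, the paths keep their order and $\operatorname{sgn}\Delta(y)=\prod_k\epsilon_k^{k-1}$. Otherwise, exchanging the first pair reverses the sign of $\Delta(y)$. Theorem 1 and Lemma 5 give
$$
p(M)=\mathbb E\Big[\operatorname{sgn}\Delta(y)\prod_k\epsilon_k^{k-1}\Big].
$$
By Lemma 4, $y$ has law $\prod_k|y_k|^{k-1}\,\mathcal G(dy)$ with $\mathcal G$ symmetric. Define $y',\epsilon',\mathcal G'$ in the same way from $M'$.

Write $M'M=(M'Q)L$. Since $M'Q$ is independent of $M$ and has the law of $M'$, the vector associated with $M'M$ has the law of the coordinatewise product $yy'$. If a bounded function $\psi(y,y')$ is antisymmetric under simultaneous permutations, then
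$$
\mathbb E\Big[\psi\prod_k(\epsilon_k\epsilon_k')^{k-1}\Big]=\frac1{n!}\iint\psi\,\Delta(yy')\,\mathcal G(dy)\,\mathcal G'(dy').
$$
Among such $\psi$ with $|\psi|\le1$, this is maximised by $\operatorname{sgn}\Delta(yy')$, which gives $p(M'M)$. The choice $\operatorname{sgn}\Delta(y\epsilon')$ gives $p(M)$. ∎

## 4. The proof of Theorem 1

For bounded functions $a$ and $b$, write $a_k=a(y_k)$ and $b_{kl}=b(\sqrt{|y_ky_l|})$. We compute the generating functionals of the two sides of Theorem 1 separately.

### 4.1. A Pfaffian for annihilating paths

Consider $n$ random paths, paired as in Section 2.1.2. Path $k$ starts at $x_k$ and its end carries a real *label* $y_k$. Here the label is the final position; in Section 5 it may be a function of an exit time. We assume the following.

**(A)** Two paths that become a pair are neighbours, in the initial order, among the paths still single. The labels of the paths that remain single are strictly increasing in the initial order.

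**(B)** For each $j$, exchanging the two paths of the $j$th pair at their pairing time, which interchanges their labels, preserves the law of the system.

Put $o_{kl}=\operatorname{sgn}(x_l-x_k)$ and $e_{kl}=\operatorname{sgn}(y_l-y_k)$, and define
$$
\Omega_{kl}=e_{kl}\,a_ka_l+(o_{kl}-e_{kl})\,b_{kl},\qquad \Phi=\Big(\prod_{k<l}o_{kl}\Big)\operatorname{pf}\Omega . \tag{5}
$$
If $n$ is odd, we first add an index $n+1$ with $a_{n+1}=1$ and $o_{k,n+1}=e_{k,n+1}=1$. It represents a path that stays above all the others.

**Lemma 9.** *Under (A) and (B),*
$$
\mathbb E\Big[\prod_{k\text{ single}}a_k\prod_{\text{pairs }\{k,l\}}b_{kl}\Big]=\mathbb E\,\Phi .
$$

**Proof.** Renumbering the paths multiplies both factors of $\Phi$ by the same sign. So in algebraic identities we may assume that $o_{kl}=1$ for $k<l$.

Let $\Omega'$ be the matrix obtained when $y_k$ and $y_{k+1}$ are interchanged. Interchange rows and columns $k,k+1$ of $\Omega'$. The resulting matrix has Pfaffian $-\operatorname{pf}\Omega'$. Above the diagonal it agrees with $\Omega$, except that its $(k,k+1)$ entry is $\Omega_{k,k+1}-2b_{k,k+1}$. Hence
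$$
\tfrac12(\operatorname{pf}\Omega+\operatorname{pf}\Omega')=b_{k,k+1}\operatorname{pf}\big(\Omega_{ij}:i,j\ne k,k+1\big). \tag{6}
$$
Let $\Phi_j$ be the product of $b_{kl}$ over the first $j$ pairs, multiplied by the expression (5) for the remaining indices. If there is no $j$th pair, let $\Phi_j=\Phi_{j-1}$. By (A), (B) and (6), $\mathbb E\,\Phi_j=\mathbb E\,\Phi_{j-1}$.

Once all pairs have been removed, (A) gives $e_{kl}=o_{kl}$ on the remaining indices. Then (5) reduces to $\operatorname{pf}(a_ka_l:k<l)=\prod_k a_k$. ∎

The paths $\epsilon_ke^{W_k}$ satisfy (B) by Lemma 5. They satisfy (A) by continuity, since two bridges with the same endpoint almost surely meet before time $t$. For these paths,
$$
o_{kl}=\operatorname{sgn}y_l\quad(k<l),\qquad \prod_{k<l}o_{kl}=\prod_k(\operatorname{sgn}y_k)^{k-1}. \tag{7}
$$
Theorem 1 will follow once we show that, with $\Phi$ given by (5) and (7), and for bounded continuous $a,b$,
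$$
\mathbb E\Big[\prod_{\lambda\in\Lambda(M)}a(\lambda)\prod_{r\in\Pi(M)}b(r)\Big]=\mathbb E\,\Phi . \tag{8}
$$

### 4.2. Two changes of variables

Let $f$ be a bi-invariant Schwartz function on $n\times n$ matrices. Give $O(n)$ the volume form $\bigwedge_{i<j}(Q^TdQ)_{ij}$, and let $V_n=2^{-n}\operatorname{vol}O(n)$. Thus $V_1=1$ and $V_2=\pi$. Define
$$
g(y)=V_n\int f(\operatorname{diag}(y)+U)\,dU,
$$
where $U$ ranges over strictly lower triangular matrices. The function $g$ is even in each variable. The factorisation $M=QL$ has Jacobian $\prod_kr_k^{k-1}$, so
$$
\int\psi(r_1,\dots,r_n)f(M)\,dM=\int_{\mathbb R^n}\psi(|y_1|,\dots,|y_n|)\prod_k|y_k|^{k-1}g(y)\,dy . \tag{9}
$$
If $f$ is a probability density, Lemma 4 shows that $g$ is symmetric. For $n=2$ symmetry holds for every $f$, because interchanging the diagonal entries of a triangular $2\times2$ matrix preserves its singular values.

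The second change of variables is the real Schur decomposition, see [9]. Let $n=p+2q$, and write $M=Q(Z+U)Q^T$. Here $Z$ is block diagonal, with $1\times1$ blocks $x_1<\dots<x_p$ followed by $2\times2$ blocks $Z_1,\dots,Z_q$ having non-real eigenvalues, and $U$ is strictly block lower triangular. The matrix $Q$ is taken modulo $O(1)^p\times O(2)^q$, a quotient of volume $V_n/\pi^q$. A matrix with simple spectrum and $q$ conjugate pairs has $q!$ such representations.

To find the Jacobian, put $\omega=Q^TdQ$ and let $B_i$ be the $i$th diagonal block. For $i<j$, block $(i,j)$ of $Q^T\,dM\,Q$ equals $\omega_{ij}B_j-B_i\omega_{ij}$, plus terms involving blocks of $\omega$ further from the diagonal. The Jacobian $\mathcal J$ is therefore the product of $|\lambda-\lambda'|$ over pairs of eigenvalues from different blocks.

Let $I_q$ be the integral of $f\prod a\prod b$ over matrices with $q$ conjugate pairs. Then
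$$
I_q=\frac{V_n}{\pi^qq!}\int\prod_{i\le p}a(x_i)\prod_{j\le q}b(|\det Z_j|^{1/2})\;\mathcal J\,f_q(Z)\,dZ,\qquad f_q(Z)=\int f(Z+U)\,dU, \tag{10}
$$
with $Z$ restricted as above. The function $f_q$ is Schwartz and is bi-invariant in each block.

### 4.3. A single conjugate pair

For a $2\times2$ matrix $Z$ with eigenvalues $z,z'$, and integers $1\le k<l$, put
$$
s_{kl}(Z)=\frac{z^{k-1}z'^{\,l-1}-z^{l-1}z'^{\,k-1}}{z'-z}.
$$

**Lemma 10.** *Let $n=2$, and let $f,g$ be as above. Then*
$$
\int_{z\notin\mathbb R}b(|\det Z|^{1/2})\,s_{kl}(Z)f(Z)\,dZ
=\iint\big[\operatorname{sgn}y'-\operatorname{sgn}(y'-y)\big]\,y^{k-1}y'^{\,l-1}\,b(|yy'|^{1/2})\,g(y,y')\,dy\,dy' .
$$

**Proof.** We compute the integral over all $Z$ and subtract the integral over $Z$ with real eigenvalues.

Let $m=l-k-1$. Then $s_{kl}(Z)=(\det Z)^{k-1}H_m(Z)$, where $H_m(Z)$ is the trace of the map $P\mapsto P\circ Z$ on homogeneous polynomials of degree $m$ in two variables. Average the map $P\mapsto P\circ(OZ)$ over $O\in SO(2)$. For odd $m$ the average is zero. For even $m$ it is the rank one map sending $P$ to $\bar P\,|Zv|^m$, where $\bar P$ is the mean of $P$ on the unit circle. Its trace is the mean of $|Zv|^m$ on the unit circle.

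By bi-invariance of $f$, we may therefore replace $H_m(Z)$ by $\mathbb I(m\text{ even})\,r_2^m$. A reflection then replaces $(\det Z)^{k-1}$ by $\mathbb I(k\text{ odd})\,(r_1r_2)^{k-1}$. By (9), the integral over all $Z$ is
$$
\mathbb I(k\text{ odd},\ l\text{ even})\iint|y|^{k-1}|y'|^{l-1}\,b\,g=\iint\operatorname{sgn}(y')\,y^{k-1}y'^{\,l-1}\,b\,g ,
$$
since $bg$ is even in each variable.

By the Schur decomposition with $q=0$ and the symmetry of $g$, the integral over $Z$ with real eigenvalues is
$$
\iint_{y<y'}\big(y^{k-1}y'^{\,l-1}-y^{l-1}y'^{\,k-1}\big)\,b\,g=\iint\operatorname{sgn}(y'-y)\,y^{k-1}y'^{\,l-1}\,b\,g .\qquad∎
$$

### 4.4. Proof of (8) for a Schwartz density

Suppose that $M$ has a Schwartz density $f$. Let $z_j,\bar z_j$ be the eigenvalues of $Z_j$. The eigenvalue differences in $\mathcal J$ that involve a $2\times2$ block occur in conjugate pairs. Hence no absolute values are needed, and
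$$
\mathcal J=\frac{\Delta(x_1,\dots,x_p,z_1,\bar z_1,\dots,z_q,\bar z_q)}{\prod_j(\bar z_j-z_j)}
=\sum_\sigma\operatorname{sgn}\sigma\prod_{i\le p}x_i^{\sigma(i)-1}\prod_{j\le q}s_{k_jl_j}(Z_j).
$$
The sum is over permutations $\sigma$ of $\{1,\dots,n\}$ for which $k_j:=\sigma(p+2j-1)$ is less than $l_j:=\sigma(p+2j)$ for every $j$.

Insert this in (10) and apply Lemma 10 to each block $Z_j$. Each application supplies a factor $V_2=\pi$ and an integral over the lower entry of the block, so $V_n\pi^{-q}f_q$ becomes $g$. As $g$ is symmetric, we may rename the variable carrying the power $k-1$ as $y_k$. Using (7), we obtain
$$
I_q=\int g(y)\prod_ky_k^{k-1}\ \frac1{q!}\sum_\sigma\operatorname{sgn}\sigma\;\mathbb I(y_{\sigma(1)}<\dots<y_{\sigma(p)})\prod_{i\le p}a_{\sigma(i)}\prod_{j\le q}(o_{k_jl_j}-e_{k_jl_j})\,b_{k_jl_j}\,dy .
$$
Fix the set $S=\{\sigma(1),\dots,\sigma(p)\}$. Exactly one ordering of $S$ satisfies the indicator, and its sign relative to the increasing ordering is $\prod_{k<l\in S}e_{kl}$. The sum over the remaining values of $\sigma$, divided by $q!$, is a Pfaffian.

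Let $\operatorname{sgn}(S)$ be the sign of the permutation that lists $S$ and then its complement, both in increasing order. Summed over $q$, the factor multiplying $g(y)\prod_ky_k^{k-1}$ is
$$
\sum_{S:\ n-|S|\text{ even}}\operatorname{sgn}(S)\prod_{k\in S}a_k\prod_{k<l\in S}e_{kl}\ \operatorname{pf}\big((o_{kl}-e_{kl})b_{kl}:k,l\notin S\big). \tag{11}
$$
For $|S|$ even, $\prod_{k\in S}a_k\prod_{k<l\in S}e_{kl}=\operatorname{pf}(e_{kl}a_ka_l:k,l\in S)$. So for even $n$, (11) is the standard expansion of the Pfaffian of a sum of two matrices, and it equals $\operatorname{pf}\Omega$. For odd $n$, the extra index must belong to $S$ in that expansion and it changes no sign, so the same holds.

By (9), $y$ has density $g(y)\prod_k|y_k|^{k-1}$. The remaining signs in $\prod_ky_k^{k-1}$ equal $\prod_{k<l}o_{kl}$ by (7). This proves (8).

### 4.5. General singular values

By conditioning we may assume that $M=O_1DO_2$ with $D$ deterministic. Almost surely the eigenvalues of $M$ are simple. Indeed, the discriminant of $OD$ is analytic in $O$, and each component of $O(n)$ contains a signed cyclic permutation, for which the characteristic polynomial of $OD$ is $z^n\pm\det D$.

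Suppose that $D$ is not scalar. For $k\ne l$, the function $r_k-r_l$ is analytic in $O_2$, and is non-zero at a suitable signed permutation in each component. So the $r_k$ are almost surely distinct. Let $G$ be an independent standard Gaussian matrix. Then $M+\eta G$ is isotropic with a Schwartz density, so it satisfies (8). As $\eta\to0$, the random variables on both sides of (8) converge almost surely and boundedly. Thus (8) holds for $M$, and Lemma 9 gives the theorem.

Finally suppose that $D=cI$. On both sides of Theorem 1 all moduli equal $c$, and there is at most one real point of each sign. The configuration is then determined by $n$ and by the product of the signs of the real points. This product is uniform on both sides. ∎

## 5. The proof of Theorem 2

### 5.1. Reduction to a skew product

For $G$, the $r_k$ are independent $\chi_k$ variables. For $T$, the $r_k^2$ are independent Beta$(k/2,\ell/2)$ variables. To see this, factor a Gaussian $(n+\ell)\times n$ matrix as $QL$, with $Q$ and $L$ independent. The top block of $Q$ is a copy of $T$, and $TL$ is a square Gaussian matrix. The $L_{kk}$ are independent $\chi_{k+\ell}$ variables and the products $r_k(T)L_{kk}$ are independent $\chi_k$ variables. This determines all joint moments of the $r_k(T)$.

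In both cases, then, $y_{j+1}$ has density $|f_j|$, where
$$
f_j(y)=\frac{y^jw(y)}{C_j},\qquad C_j=\int|y|^jw(y)\,dy,\qquad j\ge0 .
$$
Here $w(y)=e^{-y^2/2}$ in case (i), and $w(y)=(1-y^2)^{\ell/2-1}$ on $(-1,1)$ in case (ii).

Take $b=1$ in (8). Each term of a Pfaffian involves each index once, so independence gives
$$
\mathbb E\prod_{\lambda\in\Lambda}a(\lambda)=\operatorname{pf}\Big(\Theta_{ij}+\iint\operatorname{sgn}(y'-y)\,\big(a(y)a(y')-1\big)f_i(y)f_j(y')\,dy\,dy'\Big)_{0\le i<j<n}. \tag{12}
$$
Here, for $i<j$, $\Theta_{ij}=\mathbb E[\epsilon_{i+1}^i\epsilon_{j+1}^{j+1}]=\mathbb I(i\text{ even},\ j\text{ odd})$. For odd $n$ there is an extra column with entries $\int af_i$.

Now consider independent particles moving as in the theorem. Label each by its position at time $1/2$ in case (i), and by $(\tau-1)/(\tau+1)$ in case (ii), where $\tau$ is its exit time. Condition (A) holds by continuity and (B) by the strong Markov property.

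Suppose that $\phi_j$ is an integrable function such that the signed starting density $\phi_j$ produces the signed label density $f_j$. Apply Lemma 9 with $b=1$ for fixed starting points $x_0,\dots,x_{n-1}$. Multiply by $\prod_{i<j}o_{ij}\prod_j\phi_j(x_j)$ and integrate over all starting points. On the left we obtain the generating functional of the survivors for the starting density $\det(\phi_i(x_j))$ on $x_0<\dots<x_{n-1}$. On the right we obtain the Pfaffian (12), with $\Theta_{ij}$ replaced by
$$
\langle\phi_i,\phi_j\rangle=\iint\operatorname{sgn}(x'-x)\,\phi_i(x)\phi_j(x')\,dx\,dx' .
$$
It is therefore enough to find such $\phi_j$ for which $\det(\phi_i(x_j))$ is proportional to the starting density in the theorem, and
$$
\langle\phi_i,\phi_{j+1}-\phi_{j-1}\rangle=\delta_{ij}\quad\text{for }i,j\ge0,\qquad\text{where }\phi_{-1}=0 . \tag{13}
$$
Indeed, for odd $j$, (13) gives $\langle\phi_i,\phi_j\rangle=\mathbb I(i\text{ even},\ i<j)$. For even $i$ it shows that $\langle\phi_i,\phi_j\rangle$ is constant over even $j$, and hence zero. With antisymmetry this yields $\langle\phi_i,\phi_j\rangle=\Theta_{ij}$ for $i<j$. The constant of proportionality is fixed by taking $a=1$.

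The generating functions below are analytic near $u=0$ with values in $L^1$, so we may compare their coefficients.

### 5.2. The Ginibre ensemble

Define $\phi_j$ by
$$
\sum_{j\ge0}\frac{C_j}{j!}u^j\phi_j(x)=\sqrt2\,e^{u^2/2-(x-u)^2}.
$$
Then $\phi_j$ is $e^{-x^2}$ times a polynomial of degree $j$. So $\det(\phi_i(x_j))$ is proportional to $\Delta(x)e^{-|x|^2}$, the eigenvalue density of $(G+G^T)/\sqrt8$. The heat flow for time $1/2$ maps the generating function to $e^{uy}w(y)$, so it maps $\phi_j$ to $f_j$.

Let $K(u,v)$ be the skew product of the generating functions at $u$ and $v$. With $N$ standard normal,
$$
K(u,v)=2\pi e^{(u^2+v^2)/2}\,\mathbb E\operatorname{sgn}(v-u+N),\qquad\text{so}\qquad(\partial_v-v)K=2\sqrt{2\pi}\,e^{uv}.
$$
We have $C_{j+1}=jC_{j-1}$ for $j\ge1$, and $C_jC_{j+1}=2\sqrt{2\pi}\,j!$. Comparing coefficients of $u^iv^j$ gives (13).

### 5.3. Truncated orthogonal matrices

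A particle started from $x$ is a Bessel process of dimension $2-\ell$, and its exit time has the law of $x^2/\chi_\ell^2$ [18]. Let $\psi_u$ be the density of $\big(\frac{1+u}{1-u}\big)^{1/2}\chi_\ell$. For the starting density $\psi_u$, the exit time is $\frac{1+u}{1-u}$ times a ratio of independent $\chi^2_\ell$ variables. The label therefore has density
$$
q_u(y)=C_0^{-1}(1-u^2)^{\ell/2}(1-uy)^{-\ell}w(y).
$$
The same ratio appears in the skew product, giving
$$
\langle\psi_u,\psi_v\rangle=\int\operatorname{sgn}(v-y)\,q_u(y)\,dy .
$$
With $(\ell)_j$ the rising factorial, define $\phi_j$ by
$$
\sum_{j\ge0}\frac{(\ell)_jC_j}{j!}u^j\phi_j=C_0(1-u^2)^{-\ell/2}\psi_u .
$$
The formula for $q_u$ shows that $\phi_j$ produces $f_j$. Also $\phi_j(x)$ is $x^{\ell-1}e^{-x^2/2}$ times a polynomial of degree $j$ in $x^2$. So $\det(\phi_i(x_j))$ is proportional to the required density of singular values.

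The skew product $K(u,v)$ of the generating functions satisfies
$$
\big((1-v^2)\partial_v-\ell v\big)K=2C_0(1-uv)^{-\ell}.
$$
Here $C_1=2/\ell$ and $C_{j+1}=\frac j{j+\ell}C_{j-1}$ for $j\ge1$, whence $(\ell)_{j+1}C_jC_{j+1}=2C_0\,j!$. Comparing coefficients again gives (13). ∎

## 6. The proof of Theorem 3

### 6.1. Fluctuations of the Gram–Schmidt lengths

Write $\gamma_k=\mathbb E\,h_k$. Define a positive function $\theta$ on $(0,1]$ by
$$
\theta(F(x))=\frac1{xF'(x)},\qquad \theta(1)=\frac{\int s^4d\mu-x_+^4}{2x_+^4}.
$$
Constants $c,C$ below are positive and do not depend on $n$ or $k$.

**Lemma 11.**

*(a) For all $k$, $\mathbb P[\sqrt n\,|h_k-\gamma_k|>u]\le Ce^{-cu^2}$ and $0\le\gamma_{k+1}-\gamma_k\le C/n$. Also $\gamma_n=\log x_n+O(1/n)$.*

*(b) If $k/n\to\alpha\in(0,1)$, then $\gamma_k\to\log F^{-1}(\alpha)$.*

*(c) The function $\theta$ is continuous. For each $\delta>0$, $n(\gamma_{k+1}-\gamma_k)-\theta(k/n)\to0$ uniformly over $\delta n\le k<n$.*

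*(d) For any fixed number of distinct indices with $k/n\to\alpha\in(0,1]$, the variables $\sqrt n\,(h_k-\gamma_k)$ converge in law to independent $N(0,\theta(\alpha))$ variables.*

**Proof.** *Concentration.* The $r_k$ are those of $DO$, where $D=D_n$, and we may take $O$ Haar distributed on $SO(n)$. We use the concentration inequality on this group [1, Theorem 4.4.27]: a function with Lipschitz constant $\kappa$ in the Hilbert–Schmidt norm deviates from its mean by more than $\kappa u/\sqrt n$ with probability at most $Ce^{-cu^2}$.

The quantity $r_k^{-2}$ is a diagonal entry of the inverse of the submatrix of $O^TD^2O$ indexed by $k,\dots,n$. So $h_k$ has a bounded Lipschitz constant, which gives the tail bound. Put $\eta_k=h_{k+1}-h_k$. Since $\mathbb E\,e^{-\eta_k}=1$ by Lemma 4,
$$
\gamma_{k+1}-\gamma_k=\log\mathbb E\,e^{-(\eta_k-\mathbb E\eta_k)}=\tfrac12\operatorname{Var}\eta_k+O(n^{-3/2}). \tag{14}
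$$
This is non-negative by Jensen's inequality, and is $O(1/n)$.

*Gaussian limit.* Let $k\ge\delta n$ and condition on the last $n-k$ columns of $O$. Let $E_k$ be their orthogonal complement. Then $r_k^2=v^T\Sigma_kv$, where $v$ is uniform on the unit sphere of $E_k$. By the Schur complement formula, $\Sigma_k$ is the inverse of the compression of $D^{-2}$ to $E_k$. Its eigenvalues $\beta_i$ lie in a fixed compact subset of $(0,\infty)$. Let $m_k$ and $v_k$ be their empirical mean and variance, and set
$$
\theta_k=\frac{n\,v_k}{2k\,m_k^2}.
$$
As functions of $O$, both $m_k$ and $\theta_k$ have Lipschitz constants $O(n^{-1/2})$. Their standard deviations are therefore $O(1/n)$. Interlacing of eigenvalues gives $|\theta_{k+1}-\theta_k|=O(1/n)$. These bounds may depend on $\delta$.

Write $v=g/|g|$ with $g$ standard Gaussian in an eigenbasis of $\Sigma_k$. Then
$$
r_k^2-m_k=|g|^{-2}\sum_{i\le k}(\beta_i-m_k)(g_i^2-1).
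$$
This has conditional mean zero and variance $O(1/n)$, so $\gamma_k=\frac12\mathbb E\log m_k+O(1/n)$. Since $m_n=x_n^2$, part (a) is complete.

By Lyapunov's central limit theorem, the conditional characteristic function of $\sqrt n\,(h_k-\frac12\log m_k)$ is $e^{-\theta_ku^2/2}+o(1)$, uniformly in the conditioning. The variables $h_l$ with $l>k$ are determined by the conditioning. Successive conditioning now shows that the $\sqrt n\,(h_k-\gamma_k)$, for finitely many distinct indices, are asymptotically independent centred Gaussians with variances $\mathbb E\,\theta_k$. With (14) and the tail bound, this gives
$$
n(\gamma_{k+1}-\gamma_k)=\mathbb E\,\theta_k+o(1)\qquad\text{uniformly over }\delta n\le k<n . \tag{15}
$$

*Identification of the limit.* Part (b) is Newman's formula [24], and we include a proof. Realise $E_k^\perp$ as the column space of a Gaussian $n\times(n-k)$ matrix $\Gamma$ with rows $\Gamma_i$. Let $P$ project orthogonally to the columns of $D\Gamma$, and let $s_i$ be the entries of $D$. Then
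$$
k=\sum_iP_{ii},\qquad km_k=\sum_is_i^2P_{ii},\qquad P_{ii}=\frac1{1+s_i^2\,\Gamma_iS_i^{-1}\Gamma_i^T},\qquad S_i=\sum_{j\ne i}s_j^2\,\Gamma_j^T\Gamma_j .
$$
Since $k/n\to\alpha>0$, with probability tending to one all the matrices $S_i/n$ have spectrum in a fixed compact subset of $(0,\infty)$. On this event their inverse traces $\operatorname{Tr}S_i^{-1}$ differ by $O(1/n)$. Concentration of Gaussian quadratic forms gives $\Gamma_iS_i^{-1}\Gamma_i^T=1/w+o(1)$ in probability, uniformly in $i$, where $1/w=\operatorname{Tr}S_1^{-1}$ is bounded above and below. Hence
$$
\alpha=w\,\mathcal S(w)+o(1),\qquad \alpha\, m_k=w(1-\alpha)+o(1).
$$
Comparison with (2) proves (b).

Finally, sum (15) over $\delta' n$ consecutive indices, use (b) and $|\theta_{k+1}-\theta_k|=O(1/n)$, and let $\delta'\downarrow0$. For $\alpha<1$ this shows that $\mathbb E\,\theta_k\to(\log F^{-1})'(\alpha)=\theta(\alpha)$. Also $\theta_n\to\theta(1)$, because $\Sigma_n=D^2$. The bound on increments makes the convergence uniform and the limit continuous on $[\delta,1]$. This proves (c) and (d). ∎

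### 6.2. Local limits

We prove (i) and (ii) together.

- In case (i), put $\alpha=F(x)$, $c_0=\log x$ and $J=\mathbb R$. By Lemma 11(a), (b), we can choose $k_0$ with $\gamma_{k_0}=c_0+O(1/n)$ and $k_0/n\to\alpha$.
- In case (ii), put $\alpha=1$, $c_0=\log x_n$, $J=(-\infty,0]$ and $k_0=n$.

Take $t=\sigma^2=\theta(\alpha)/n$ in the construction of the bridges. Subtract a common linear function from them and apply Brownian scaling, neither of which affects which paths meet. They become bridges on $[0,1]$ from
$$
z_k=(k-k_0)\sigma\qquad\text{to}\qquad\xi_k=(h_k-c_0)/\sigma .
$$
Consider finitely many distinct indices for which $z_k$ converges. By Lemma 11(c), (d), the displacements $\xi_k-z_k$ converge to independent standard normals. The corresponding paths therefore converge to independent Brownian motions.

Let $\mathcal C_n$ be the set of final positions of the rescaled coalescing system. Let $\mathcal C_\infty$ be coalescing Brownian motions at time one, started from a dense sequence $u_1,u_2,\dots$ in $J$. Fix a bounded continuous $\varphi\ge0$, with compact support in case (i) and with support bounded below in case (ii). Write $\mathcal C(\varphi)$ for the sum of $\varphi$ over a set $\mathcal C$.

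*Step 1: the intensity.* By (4),
$$
\mathbb E\,\mathcal C_n(\varphi)=\mathbb E\,\varphi(\xi_n)+\sum_{k<n}\mathbb E\big[\varphi(\xi_k)\,(1-e^{-\sigma(\xi_{k+1}-\xi_k)})_+\big].
$$
By Lemma 11(c), the increments of $\gamma_k$ are at least $\sigma^2/2$ when $|k-k_0|\le\delta n$, for some $\delta>0$. They are non-negative everywhere. Hence $\mathbb E(\xi_k-\xi_{k_0})$ has the sign of $z_k$ and modulus at least $c|z_k|$, for all $k$. Lemma 11(a) and the Cauchy–Schwarz inequality now bound the $k$th term of the sum by $C\sigma e^{-cz_k^2}$.

With $N,N'$ independent standard normals, dominated convergence gives
$$
\mathbb E\,\mathcal C_n(\varphi)\ \longrightarrow\ \mathbb I(J\ne\mathbb R)\,\mathbb E\,\varphi(N)+\int_J\mathbb E\big[\varphi(z+N)\,(N'-N)_+\big]\,dz . \tag{16}
$$
The same calculation applies to ordinary coalescing Brownian motions started from the points $z_k\in J$, for which the $\xi_k-z_k$ are exactly independent standard normals. That system can be realised as a subset of $\mathcal C_\infty$. Therefore
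$$
\lim_n\mathbb E\,\mathcal C_n(\varphi)\le\mathbb E\,\mathcal C_\infty(\varphi). \tag{17}
$$

*Step 2: finitely many paths suffice.* Fix $m$, and choose indices $k_1,\dots,k_m$ with $z_{k_i}\to u_i$. Give these indices the highest ranks, which by Corollary 7 does not change the law of $\mathcal C_n$. Their trajectories then depend only on their own $m$ paths. Let $\mathcal C_n^m\subset\mathcal C_n$ be their final positions, and let $\mathcal C_\infty^m\subset\mathcal C_\infty$ be the final positions of the particles started from $u_1,\dots,u_m$.

For finitely many independent Brownian motions, the mergers almost surely occur at distinct times different from one, and at each merger the two paths cross. The final set is thus an almost surely continuous function of the paths. So $\mathcal C_n^m$ converges in law to $\mathcal C_\infty^m$. These sets have at most $m$ points, so the means converge too. As $m\to\infty$, $\mathcal C_\infty^m$ increases to $\mathcal C_\infty$; in particular $\mathbb E\,\mathcal C_\infty(\varphi)$ is finite, by (16). By (17),
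$$
\lim_{m\to\infty}\limsup_{n\to\infty}\mathbb E\big[\mathcal C_n(\varphi)-\mathcal C_n^m(\varphi)\big]=0 .
$$
It follows that $\mathbb E\,e^{-\mathcal C_n(\varphi)}\to\mathbb E\,e^{-\mathcal C_\infty(\varphi)}$. Hence $\mathcal C_n$ converges in law to $\mathcal C_\infty$, and the same is true after thinning.

*Step 3: conclusion.* By Corollary 7 and Brownian scaling, the points $(\log\lambda-c_0)/(\sqrt2\,\sigma)$, with $\lambda$ ranging over the positive eigenvalues, converge to $\Xi_J$. Now linearise the logarithm and use
$$
\frac1{2\sigma^2x^2}=\pi n\varrho(x),
$$
with $x=x_+$ in case (ii). This gives the stated convergence of point processes.

In case (ii), (16) shows that the limiting expected number of points above a level $R$ tends to zero as $R\to\infty$. Hence the largest point also converges.

### 6.3. The global density

Since $-M_n$ has the law of $M_n$, we may assume that $\varphi$ is even, and we apply (4). By Lemma 11(a), each term of the sum over $k<n$ is $O(n^{-1/2})$.

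If $k/n\to\alpha\in(0,1)$, then $r_k\to F^{-1}(\alpha)$ in probability and $\sqrt n\,(h_{k+1}-h_k)$ converges in law to $N(0,2\theta(\alpha))$. The positive part of this limit has mean $\sqrt{\theta(\alpha)/\pi}$. Therefore
$$
\frac1{\sqrt n}\,\mathbb E\sum_{\lambda\in\Lambda(M_n)}\varphi(\lambda)\ \longrightarrow\ \int_0^1\varphi(F^{-1}(\alpha))\sqrt{\frac{\theta(\alpha)}\pi}\,d\alpha=\int_{x_-}^{x_+}\varphi(x)\sqrt{2\varrho(x)}\,dx ,
$$
which is (iii). ∎
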